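# Every countable group embeds in a McDuff superrigid group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We embed every countable group in an ICC group $G$ such that the groups $H$ with $L(H)\cong L(G)$ are exactly the products $G\times A$ with $A$ ICC amenable. This strengthens the existence theorem for McDuff superrigid groups stated by Ariza Mejía, Chifan, Osin and Sun. We also show that none of the previously proposed examples, which are infinite direct sums of property (T) groups, is McDuff superrigid.

## 1. Introduction

The trivial group counts as ICC, and $\mathcal R$ denotes the hyperfinite II$_1$ factor. If $L(G)$ is McDuff, then $L(G\times A)\cong L(G)$ for every countable ICC amenable group $A$. Following [AMCOS], such a group $G$ is *McDuff superrigid* if every group $H$ with $L(H)\cong L(G)$ is isomorphic to one of these products.

**Previous results.** The main theorem of Ariza Mejía, Chifan, Osin and Sun [AMCOS, Theorem 1.3] states that there are $2^{\aleph_0}$ McDuff superrigid groups. Their groups are infinite direct sums of property (T) wreath-like products with bounded cocycle. Chifan and Yang [CY, Corollary C] removed the cocycle hypothesis; this is the most general statement I know. Both rely on an infinite product rigidity statement, due to Chifan and Udrea [CU, Theorem A] and extended in [DD] and [AMCOS]. It asserts that, for suitable property (T) groups $G_n$, any $H$ with $L(H)\cong L(\bigoplus G_n)$ has the form
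$$\Big(\bigoplus_n H_n\Big)\times A,\qquad H_n\text{ ICC with property (T)},\quad A\text{ ICC amenable}.\tag{1}$$

**New results.**

**Theorem A.** *Every countable group $K$ embeds in a countable ICC group $G$ such that $L(G)$ is McDuff and, for every countable group $H$,*
$$L(H)\cong L(G)\iff H\cong G\times A\ \text{ for some ICC amenable group }A .$$
*These groups give $2^{\aleph_0}$ pairwise non-isomorphic II$_1$ factors.*

**Theorem B.** *Let $G=\bigoplus_{n\ge1}G_n$, where the $G_n$ are arbitrary nontrivial ICC groups with property (T). There is a group $H$ with $L(H)\cong L(G)$ that is not of the form (1). In particular, $G$ is not McDuff superrigid.*

Theorem A contains the statement of [AMCOS, Theorem 1.3] and adds universality. Theorem B shows that [CU, Theorem A], [AMCOS, Theorem 2.5 and Corollary 2.6] and [CY, Corollary C] are false as stated. So, to my knowledge, Theorem A also gives the first valid examples of McDuff superrigid groups.

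The faulty step in [AMCOS] is in the proof of Theorem 8.5. From decompositions $H=H_1\times\dots\times H_n\times\Theta_n$ for all $n$, it is inferred that $H=(\bigoplus H_n)\times\bigcap\Theta_n$. But an element of $H$ may have infinitely many nontrivial coordinates. This does not affect the Dehn filling theorems of [AMCOS] or the bi-exactness theorem of [CY].

**Idea of the construction.** Theorem B exploits approximately inner group automorphisms. To avoid these, we use central sequences that come from Følner sets rather than from centralizers. Our group $G$ consists of eventually constant sequences in a product of W\*-superrigid groups $W_n$, all containing one group $\Gamma$.

We recover the $W_n$ by the comultiplication and ultrapower methods of [IPV, Io, CdSS, DHI]. A lifting lemma for the height of [IPV], which needs no weak mixing, then shows that $H$ is an extension of $G$ by an amenable group. Finally, $\Gamma$ is designed so that this extension must be a direct product. That step uses the profinite closure of a unipotent element, an idea of Kar and Nikolov [KN].

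## 2. Results used

We write $[a,b]=aba^{-1}b^{-1}$. For groups $Y\le X$, $vC_X(Y)$ is the subgroup of elements with finite $Y$-conjugacy class. Distances in von Neumann algebras are measured in $\|\cdot\|_2$. The symbols $\prec$ and $\prec^s$ denote Popa's intertwining and strong intertwining.

**(C)** [Co1, Co2] If $A\ne1$ is ICC amenable, then $L(A)\cong\mathcal R$. Every automorphism of $\mathcal R$ is approximately inner, and every centrally trivial one is inner. Two approximately inner automorphisms of a separable McDuff factor, neither having a centrally trivial nonzero power, are outer conjugate.

Let $B$ be an ICC property (T) group and $S<B$ an infinite amenable malnormal subgroup. Put $W=(\mathbb Z/2)^{(B/S)}\rtimes B$.

**(W1)** [IPV, Theorem 8.3] If $L(H)\cong L(W)^t$, then $t=1$, and the isomorphism is given by a group isomorphism, a character and a unitary conjugation.

**(W2)** [IPV, Corollary 4.3] Let $\mathcal M$ be a II$_1$ factor. Suppose the relative commutant of $Q\subset\mathcal M\bar\otimes L(W)$ is strongly nonamenable relative to $\mathcal M$. Then either $Q\prec\mathcal M$, or the algebra generated by the normalizer of $Q$ intertwines into $\mathcal M\bar\otimes L(B)$ or into $\mathcal M\bar\otimes L((\mathbb Z/2)^{(B/S)}\rtimes S)$.

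Let $M=L(H)$ be a II$_1$ factor with canonical unitaries $v_h$, and let $\Delta(v_h)=v_h\otimes v_h$. Note that $\Delta(M)'\cap M\bar\otimes M=\mathbb C$.

**(D1)** [IPV, Proposition 7.2] If $\Delta(M)\prec M\bar\otimes Q$, then $M\prec Q$. If $P$ is diffuse, then $\Delta(P)\not\prec M\otimes1$.

**(D2)** [Io; DHI, Theorem 4.1] If $\Delta(P)\prec M\bar\otimes Q$, there are decreasing subgroups $\Sigma_k\le H$ with $P\prec L(\Sigma_k)$ for all $k$ and $Q'\cap M\prec L(\bigcup_kC_H(\Sigma_k))$.

**(D3)** [DHI, Theorem 6.1] Suppose $M=P_1\bar\otimes P_2$, and subgroups $\Sigma_i\le H$ satisfy $P_i\prec^sL(\Sigma_i)\prec^sP_i$. Then $H=H_1\times H_2$, and this decomposition of $M$ is unitarily conjugate to $P_1^t\bar\otimes P_2^{1/t}$ for some $t>0$.

We also use the following standard facts.

**(I1)** [V2, Lemma 2.5] In a group von Neumann algebra, $P\prec^sL(\Sigma)$ if and only if for each $\varepsilon>0$ there is a finite set $F$ such that the unit ball $(P)_1$ lies within $\varepsilon$ of $\ell^2(F\Sigma F)$.

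**(I2)** [DHI, Lemmas 2.4 and 2.6] Given $P,Q\subset M$, there is a projection $z$ commuting with the normalizer of $P$ such that $Pz\prec^sQ$ and $P(1-z)\not\prec Q$. The largest projection $p\in P'\cap M$ with $Pp$ amenable relative to $Q$ also commutes with that normalizer. Strong intertwining implies relative amenability.

**(I3)** [V1, Lemma 3.5] If $P\prec Q$, then $Q'\cap1_QM1_Q\prec P'\cap1_PM1_P$.

**(T)** If subalgebras $M_j$ increase to $M$, then the expectations $\mathbb E_{M_j}$ converge to the identity uniformly on any property (T) group of unitaries, and on the unit ball of any property (T) subfactor. A property (T) subfactor that is amenable relative to $Q$ strongly intertwines into $Q$.

## 3. Proof of Theorem B

Choose $1\ne g_n\in G_n$. The automorphism $\theta=\bigoplus_n\operatorname{Ad}g_n$ of $G$ is outer. On $L(G)$ it is the limit of the inner automorphisms $\operatorname{Ad}u_{g_1\cdots g_n}$.

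Let $S=\mathbb Z\wr\mathbb Z$, let $\sigma$ be the shift of $A_0=S^{(\mathbb Z)}$, and put
$$H=(G\times A_0)\rtimes_{\theta\times\sigma}\mathbb Z .$$
On $L(G)\bar\otimes L(A_0)\cong L(G)\bar\otimes\mathcal R$, both $\theta\otimes\sigma$ and $\mathrm{id}\otimes\sigma$ are approximately inner. All their nonzero powers move a central sequence of $L(A_0)$. By (C) they are outer conjugate. Since $L(G)$ is McDuff,
$$L(H)\cong L(G)\bar\otimes L(S\wr\mathbb Z)\cong L(G)\bar\otimes\mathcal R\cong L(G).$$

For a group $X$, let $T(X)$ be the subgroup generated by its direct factors with property (T). Such a factor has trivial image in any ICC amenable quotient of $X$, because that image is finite and normal. Hence, if $X$ has the form (1), then $T(X)=\bigoplus H_n$ is a direct factor of $X$.

The same observation gives $T(H)\subset G$. Each $G_n$ is a direct factor of $H$, since it is normal and centerless and $H$ acts on it by inner automorphisms. So $T(H)=G$. This is not a direct factor of $H$, since $\theta$ is outer. ∎

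## 4. The construction

### 4.1. The group $\Gamma$ and its actions

Let $\Lambda=\mathrm{SL}_3(\mathbb Z[1/2])$, with elementary matrices $e_{ij}(s)$. It is ICC, finitely presented, and has property (T).

All finite-dimensional unitary representations of $\Lambda$ have finite image. Indeed, $e_{12}(1)$ is conjugate to its square, so its image has finite order. The kernel is therefore infinite, and has finite index by Margulis' normal subgroup theorem.

Put $c=\mathrm{diag}(-1,-1,1)$ and
$$\Gamma=\langle\Lambda,t_1,t_2,\dots\mid[t_i,c]=1\rangle=\Lambda*_{\langle c\rangle}(\langle c\rangle\times\mathbb F_\infty).$$
The edge group is finite, so $vC_\Gamma(\Lambda)=1$.

**Proposition 1.** *There are a normal subgroup $R\lhd\Gamma$, primes $p_n\to\infty$ and countable $\Gamma$-sets $I_n$ with the following properties.*

*(a) $c$ fixes no point of $I_n$. The set $X_n$ of points with finite $\Lambda$-orbit is $\mathrm{SL}_3(\mathbb Z/p_n)$, with $\Lambda$ acting by left multiplication.*

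*(b) $|\gamma X_n\triangle X_n|/|X_n|\to0$ for every $\gamma\in\Gamma$.*

*(c) For each $r\in R$ there is a finite set $\Phi\subset\Gamma$ such that $r$ fixes $\bigcap_{\gamma\in\Phi}\gamma X_n$ pointwise for all large $n$.*

*(d) $\Gamma/R$ is simple, $[t_1,e_{12}(1)]\in R$, and $[[t_1,e_{12}(m/2)],e_{13}(l)]\notin R$ for all odd $m$ and all $l\ge1$.*

*Proof.* For odd primes $p$, let $X(p)=\mathrm{SL}_3(\mathbb Z/p)$. Let $\mathcal S$ be a nonprincipal metric ultraproduct of the groups $\mathrm{Sym}(X(p))$ with normalized Hamming metrics. It is simple [ES], and it contains $\Lambda$ via left multiplication. Let $\mathcal T\le\mathcal S$ consist of the classes of sequences of permutations commuting with $c$.

*Claim: $\mathcal S=\langle\Lambda,\mathcal T\rangle$.* Let $C\le\Lambda$ be the four-group of diagonal sign matrices, and write $X(p)=C\times Z$ as a $C$-set. The three involutions of $C$ are conjugate in $\Lambda$. So $\langle\Lambda,\mathcal T\rangle$ contains every sequence commuting with one of them.

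Their centralizers in $\mathrm{Sym}(C)$ generate $\mathrm{Sym}(C)$. Hence we obtain all sequences preserving each set $C\times\{z\}$.

We also obtain the sequences acting on the four copies of $Z$ as $(\alpha,\alpha,1,1)$, in any arrangement. Their commutators give $([\alpha,\beta],1,1,1)$. Every even permutation is a commutator, and one transposition is negligible in $\mathcal S$. Hence we obtain all sequences preserving each copy of $Z$.

By König's edge-colouring theorem, every permutation of $C\times Z$ is a product of three permutations of these two types. This proves the claim.

*The first generator.* For $g\in X(p)$ with $g_{21}\ne0$, put $\vartheta(g)=g_{11}/g_{21}$. Let
$$Y=\vartheta^{-1}\{0,1,\dots,\lfloor p/4\rfloor\}.$$
This set is $c$-invariant. Let $t\in\mathcal T$ act as $c$ on $Y$ and trivially elsewhere.

The matrix $e_{12}(s)$ commutes with $c$ and adds $s$ to $\vartheta$. Thus $[t,e_{12}(s)]$ has support $Y\triangle e_{12}(s)Y$. The density of this set tends to $0$ if $s=1$, and to $1/2$ if $s=m/2$ with $m$ odd.

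The matrix $e_{13}(l)$ adds $lg_{31}/g_{21}$ to $\vartheta$. For $p>l$, this quantity is uniform and independent of $\vartheta$ on $\{g_{21}\neq0\}$. So the support of $[t,e_{12}(m/2)]$ is not asymptotically $e_{13}(l)$-invariant, and these two elements do not commute in $\mathcal S$.

*The simple quotient.* There is a countable set $\mathcal T_0\subset\mathcal T$ containing $t$ such that $\langle\Lambda,\mathcal T_0\rangle$ is simple. To find it, start with $\{t\}$. For each pair $g\ne1$, $g'$ in the group generated so far, write $g'$ as a product of $\mathcal S$-conjugates of $g^{\pm1}$, and adjoin the elements of $\mathcal T$ needed to express the conjugators. Repeat countably often.

Enumerate $\mathcal T_0$ starting with $t$, and choose representatives commuting with $c$. This defines actions of $\Gamma$ on the sets $X(p)$. Let $R$ be the kernel of $\Gamma\to\mathcal S$. Then (d) holds.

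Pass to a sequence of primes $p_n$ along which each element of $R$ moves a vanishing proportion of points. Put $X_n=X(p_n)$, and call the actions $\sigma_n$.

*The sets $I_n$.* For each $r\in R\setminus\{1\}$, fix a word $r=g_k\cdots g_1$ in $\Lambda\cup\{t_i^{\pm1}\}$. It contains a $t$-letter, since $R\cap\Lambda=1$. Let $D_n(r)$ consist of all points $\sigma_n(g_j\cdots g_1)x$ with $0\le j\le k$ and $\sigma_n(r)x\ne x$.

A diagonal argument gives $c$-invariant sets $D_n\subset X_n$ of vanishing density such that, for each $r$, $D_n(r)\subset D_n$ for all large $n$.

Let $I_n=X_n\sqcup(\Lambda\times\mathbb N)$ as a $\Lambda$-set. Let $t_i$ act by a $c$-equivariant bijection that agrees with $\sigma_n(t_i)$ on $X_n\setminus D_n$ and maps $D_n$ into $\Lambda\times\mathbb N$. Such a bijection exists because there are infinitely many spare free $c$-orbits. Properties (a) and (b) follow.

For (c), suppose all the points $g_j\cdots g_1x$, $0\le j\le k$, lie in $X_n$. Then this path agrees with the $\sigma_n$-path. At a $t$-letter, one of its points lies outside $D_n$. For large $n$ this forces $\sigma_n(r)x=x$, so $rx=x$. ∎

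### 4.2. The groups $W_n$

Fix the countable group $K$. Let $U_n$ be the free group on $I_n$, let $V_n\le U_n$ be the free group on $X_n$, and put $E_n=U_n\rtimes\Gamma$. Then $vC_{E_n}(\Lambda)=V_n$.

Every countable group $Y=\{y_1,y_2,\dots\}$ is malnormal in a finitely generated group. Take the classical HNN extension of $Y*F(a,b)$ sending $a\mapsto b$ and $b^{-i}ab^i\mapsto y_ia^{-i}ba^i$ for $i\geq1$. Both associated subgroups map injectively to $F(a,b)$, so they meet the conjugates of $Y$ trivially. Malnormality follows from the action on the Bass–Serre tree.

Let $E_n^*$ be such an overgroup of $E_n*K$. Let $S=\mathbb Z\wr\mathbb Z$, which is finitely generated, torsion-free, amenable and ICC. Apply [AMO, Theorem 1.1] to an infinite hyperbolic property (T) group. This gives a property (T) group $B_n$ hyperbolic relative to $E_n^**S$.

Peripheral subgroups are almost malnormal [AMO, Section 4]. Consequently $B_n$ is ICC, $S$ is malnormal in $B_n$, $E_n$ is almost malnormal in $B_n$, and $E_n$ acts freely on $B_n/S$. Put
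$$W_n=(\mathbb Z/2)^{(B_n/S)}\rtimes B_n .$$
Both (W1) and (W2) apply to $W_n$. If $d$ generates the copy of $\mathbb Z/2$ at the coset $S$, then
$$vC_{W_n}(B_n)=1,\qquad vC_{W_n}(S)=\{1,d\},\qquad W_n=\langle B_n,d\rangle.\tag2$$
No infinite subgroup of $E_n$ fixes a nontrivial element of the base. Therefore
$$E_n\text{ is almost malnormal in }W_n,\qquad vC_{W_n}(\Lambda)=V_n.\tag3$$

### 4.3. The group $G$

Each $W_n$ contains $\Gamma$. Define
$$G=\Big\{(g_n)\in\prod_nW_n:\ \text{there is }\gamma\in\Gamma\text{ with }g_n=\gamma\text{ for all large }n\Big\}.$$
This is a countable ICC group containing $K$. Let $\pi_n:G\to W_n$ be the coordinate maps. We view $W_n\le G$ as the $n$-th coordinate and $\Gamma\le G$ as the constant sequences. By (3),
$$V:=\bigoplus_nV_n=vC_G(\Lambda),$$
and $V$ is ICC. Let $G_m\cong W_1\times\dots\times W_m\times\Gamma$ consist of the elements that are constant beyond coordinate $m$. These subgroups increase to $G$.

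**Lemma 2.** *$L(G)$ is McDuff.*

*Proof.* Put $s_n=|X_n|^{-1/2}\sum_{x\in X_n}u_x\in L(V_n)$. Haagerup's inequality gives $\|s_n\|\le2$. By Proposition 1(b), $(s_n)$ is a central sequence. By freeness, $\|s_ns_n^*-s_n^*s_n\|_2^2=2-2/|X_n|$. McDuff's criterion applies. ∎

**Lemma 3.** *Given finite sets $F_n\subset W_n$ for $n\le m+1$, there is a finite set $F\subset G$ such that, for every $\lambda\in\Lambda$,*
$$\{g\in G_m:\pi_n(g)\in F_n\lambda F_n\text{ for all }n\le m+1\}\subset F\lambda F .$$

*Proof.* Let $a,b\in F_{m+1}$. If $a\lambda b\in\Gamma$ for infinitely many $\lambda$, then $a\Lambda a^{-1}\cap\Gamma$ is infinite. By (3), $a\in E_{m+1}$, and hence $b\in E_{m+1}$. For these $\lambda$ we have $a\lambda b=\bar a\lambda\bar b$, where the bar denotes the retraction $E_{m+1}\to\Gamma$.

The remaining pairs $(a,b)$ involve only finitely many $\lambda$. So there is a finite $F'\subset\Gamma$ with $\Gamma\cap F_{m+1}\lambda F_{m+1}\subset F'\lambda F'$ for all $\lambda$. Take $F=F_1\times\dots\times F_m\times F'$. ∎

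## 5. Two analytic lemmas

The first lemma compensates for the fact that $W_n$ does not have property (T).

**Lemma 4.** *Let $\mathcal P$ be a II$_1$ amplification of $L(W_n)$. If unital subalgebras $\mathcal P_j$ increase to $\mathcal P$, then $\mathcal P\prec\mathcal P_j$ for some $j$.*

*Proof.* Amplify $L(S)\subset L(B_n)\subset L(W_n)$ to subfactors $L_0\subset L_1\subset\mathcal P$. Then $L_1$ has property (T). By (2),
$$L_1'\cap\mathcal P=\mathbb C,\qquad L_0'\cap\mathcal P=\mathbb Ce_1\oplus\mathbb Ce_2,\qquad \mathcal P=L_1\vee\{e_1\},$$
where the projections $e_i$ have trace $1/2$.

Let $f_j$ be the Jones projection of $\mathcal P_j$. By (T), averaging over $\mathcal U(L_1)$ and taking a spectral projection gives projections $f\in L_1'\cap\langle\mathcal P,f_j\rangle$ with $\|f-f_j\|_{2,\mathrm{Tr}}\to0$. Also $\|f_j(e_1-e_2)f_j\|_{2,\mathrm{Tr}}\to1$. Fix $j$ so large that
$$\operatorname{Tr}f<3/2,\qquad f(e_1-e_2)f\ne0 .$$

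Write $fL^2(\mathcal P)\cong p(\ell^2\otimes L^2(\mathcal P_j))$ as a right module, with $p\in B(\ell^2)\bar\otimes\mathcal P_j$ and $\operatorname{Tr}p=\operatorname{Tr}f$. This gives a homomorphism $\theta:L_1\to p(B(\ell^2)\bar\otimes\mathcal P_j)p$ and a row $\xi=\xi p$ of vectors in $L^2(\mathcal P)$ with $x\xi=\xi\theta(x)$ for $x\in L_1$. For $x\in\mathcal P$, the matrix of $fxf$ is $\mathbb E_{\mathcal P_j}(\xi^*x\xi)$, with the expectation applied entrywise.

Since $\xi\xi^*$ commutes with $L_1$, it is scalar. Rescale $\xi$ to $w$ with $ww^*=1$. Put $e=w^*w$ and $g_i=w^*e_iw$, and let
$$\mathcal E=\theta(L_0)'\cap p(B(\ell^2)\bar\otimes\mathcal P)p .$$
Then $e\mathcal Ee=\mathbb Cg_1\oplus\mathbb Cg_2$. So $g_1,g_2$ are inequivalent minimal projections of $\mathcal E$, each of trace $1/2$. Since $\operatorname{Tr}(p-e)<1/2$, they are central in $\mathcal E$.

The element $y=\mathbb E_{\mathcal P_j}(g_1-g_2)$ is nonzero and lies in $\mathcal E$. Write $ye=\alpha_1g_1+\alpha_2g_2$. Then
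$$0<\operatorname{Tr}(y^2)=\operatorname{Tr}(y(g_1-g_2))=(\alpha_1-\alpha_2)/2 .$$
The algebra $\theta(L_1)\vee\{y\}\subset p(B(\ell^2)\bar\otimes\mathcal P_j)p$ commutes with $e$. Thus $x\mapsto wxw^*$ is a normal homomorphism on it. Its image contains $L_1$ and $e_1$, so it is onto $\mathcal P$. A homomorphic right inverse, together with $w$, gives $\mathcal P\prec\mathcal P_j$. ∎

For $x\in L(H)$, write $x(h)=\tau(xv_h^*)$.

**Lemma 5 (lifting).** *Let $\Lambda$ be a countable group whose finite-dimensional unitary representations all have finite image. Let $\lambda\mapsto u_\lambda\in\mathcal U(L(H))$ be a homomorphism with*
$$\delta:=\inf_\lambda\max_h|u_\lambda(h)|>0 .$$
*Then there are a subgroup $\tilde\Lambda\le\Lambda\times H$ and a nonzero $\xi\in\ell^2(H)$ such that the projection $\tilde\Lambda\to\Lambda$ has finite kernel and finite-index image, and $u_\lambda\xi=\xi v_h$ for all $(\lambda,h)\in\tilde\Lambda$.*

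*Proof.* **Step 1: an invariant measure.** Let $\mathbb B$ be the unit ball of $L(H)$ with the weak operator topology. For $\varphi\in C_c(\mathbb B\setminus\{0\})$, put
$$\tilde\varphi(x)=\sum_{h\in H}\int_{\mathbb T}\varphi(\zeta xv_h)\,d\zeta .$$
We claim that $\lambda\mapsto\tilde\varphi(u_\lambda)$ is weakly almost periodic.

Choose a finite set $F\subset H$ such that $\psi(x)=\sum_{a\in F}|x(a)|^2$ is positive on the support of $\varphi$. Approximate $\varphi/\psi$ uniformly on $\mathbb B$ by polynomials in the coordinates and their conjugates. Since $\sum_h\psi(xv_h)\le|F|$, the function $\tilde\varphi$ is a uniform limit of linear combinations of functions
$$x\mapsto\sum_h\prod_{i=1}^kx(a_ih)\overline{x(b_ih)},\qquad k\ge1 .$$
Let $\Theta$ be the Jones projection of the diagonal copy of $L(H)$ in $L(H^k)$. At $x=u_\lambda$, the displayed sum equals
$$\operatorname{Tr}\big(v_b\Theta v_a^*\cdot u_\lambda^{\otimes k}\Theta(u_\lambda^{\otimes k})^*\big),$$
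where $a=(a_i)$ and $b=(b_i)$. This is a coefficient of a unitary representation of $\Lambda$, which proves the claim.

Applying the invariant mean on weakly almost periodic functions to $\lambda\mapsto\tilde\varphi(u_\lambda)$ defines a Radon measure $\nu$ on $\mathbb B\setminus\{0\}$. It is invariant under all maps $x\mapsto u_\lambda xv_h$.

The measure is nonzero: if $\varphi\ge0$ equals $1$ on $\{|\tau(x)|\ge\delta\}$, then $\tilde\varphi(u_\lambda)\ge1$. Moreover
$$\int|\tau(x)|^2\,d\nu\le1,\tag4$$
because $0\le\varphi\le|\tau|^2$ implies $\tilde\varphi(u_\lambda)\le1$.

**Step 2: a precompact orbit modulo $H$.** The $\|\cdot\|_2$-balls are Borel, and $\mathbb B$ is $\|\cdot\|_2$-separable. So there is $\xi_0\ne0$ all of whose $\|\cdot\|_2$-neighbourhoods have positive measure.

Let $D\subset\mathbb B$ be the open ball about $\xi_0$ of radius $\varepsilon<\|\xi_0\|_2/2$. We have
$$\|\xi_0v_h-\xi_0\|_2\to\sqrt2\|\xi_0\|_2\quad\text{as }h\to\infty.\tag5$$
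Hence the sets $Dv_h$ cover each point at most $k$ times, for some finite $k$. For every $\lambda$,
$$0<\int_D\|x\|_2^2\,d\nu=\sum_h\int_{u_\lambda Dv_h}|\tau(x)|^2\,d\nu\le k\int_{\bigcup_hu_\lambda Dv_h}|\tau(x)|^2\,d\nu .$$
By (4), only boundedly many of the sets $\bigcup_hu_\lambda Dv_h$ can be pairwise disjoint. Therefore $\{u_\lambda\xi_0\}$ is totally bounded for the $\Lambda$-invariant pseudometric $d(x,y)=\inf_h\|xv_h-y\|_2$.

**Step 3: the subgroup.** The closure of the image of $\Lambda$ in the isometry group of the completed orbit is compact. By the hypothesis on $\Lambda$ and the Peter–Weyl theorem, it is profinite.

By (5), we may choose $0<\varepsilon<\|\xi_0\|_2$ such that $\|\xi_0v_h-\xi_0\|_2<3\varepsilon$ implies $\xi_0v_h=\xi_0$. There is a finite-index subgroup $\Lambda_0\le\Lambda$ with $d(u_\lambda\xi_0,\xi_0)<\varepsilon$ for all $\lambda\in\Lambda_0$. Put
$$\tilde\Lambda=\{(\lambda,h)\in\Lambda_0\times H:\|u_\lambda\xi_0v_h^*-\xi_0\|_2<\varepsilon\}.$$
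This set is symmetric and projects onto $\Lambda_0$ with finite fibres.

A product $(\lambda,h)$ of two of its elements moves $\xi_0$ by less than $2\varepsilon$. Choose $(\lambda,h')\in\tilde\Lambda$. Then $\|\xi_0v_h^*-\xi_0v_{h'}^*\|_2<3\varepsilon$, so these vectors are equal and $(\lambda,h)\in\tilde\Lambda$. Thus $\tilde\Lambda$ is a subgroup.

Take for $\xi$ the element of least norm in the closed convex hull of the $\tilde\Lambda$-orbit of $\xi_0$. It is invariant, and it is nonzero since $\varepsilon<\|\xi_0\|_2$. ∎

## 6. Recovering the coordinates

From now on $M=L(G)=L(H)$, with canonical unitaries $u_g$ and $v_h$, and $\Delta$ is the comultiplication of $H$. Put $P_n=L(W_n)$ and $Q_n=L(\ker\pi_n)$, so that $M=P_n\bar\otimes Q_n$.

**Proposition 6.** *For each $n$ there are an epimorphism $\rho_n:H\to W_n$, a decomposition $H=H_n\times\ker\rho_n$, and a unitary $w_n\in M$ such that $w_n^*L(H_n)w_n=P_n$ and*
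$$w_n^*v_hw_n\in u_{\rho_n(h)}Q_n\qquad(h\in H).\tag6$$
*Moreover, $\rho_m(H_n)=1$ for $m\ne n$.*

*Proof.* Call a norm-bounded set $\mathcal X\subset M$ *$n$-tight* if for every $\varepsilon>0$ it lies within $\varepsilon$ of $\ell^2(\pi_n^{-1}F)$ for some finite $F\subset W_n$. For subsets of $M\bar\otimes M$, use $\ell^2(G\times\pi_n^{-1}F)$ instead. A subset of $H$ is $n$-tight if its set of unitaries $v_h$ is.

Products of two $n$-tight sets are $n$-tight. By (I1), a subalgebra has $n$-tight unit ball exactly when it strongly intertwines into $Q_n$, respectively $M\bar\otimes Q_n$. We have
$$\operatorname{dist}\big(\Delta(x),\ell^2(G\times\pi_j^{-1}F)\big)^2=\sum_h|x(h)|^2\operatorname{dist}\big(v_h,\ell^2(\pi_j^{-1}F)\big)^2 .$$
Markov's inequality, applied with summable errors, gives the following criterion.

> $(*)$ For bounded $\mathcal X$, the set $\Delta(\mathcal X)$ is $j$-tight if and only if, for every $\varepsilon>0$, $\mathcal X$ lies within $\varepsilon$ of $\ell^2(\mathcal C)$ for some $j$-tight $\mathcal C\subset H$.

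Write $n\to j$ if $\Delta(Q_n)\prec^sM\bar\otimes Q_j$. Equivalently, $\Delta$ maps $n$-tight sets to $j$-tight sets. If $j\to l$, then $j$-tight subsets of $H$ are $l$-tight. By $(*)$, the relation $\to$ is transitive.

**Step 1: $n\to n$.** Suppose $n\not\to j$. By (I2), $\Delta(Q_n)\not\prec M\bar\otimes Q_j$. The normalizer of $\Delta(Q_n)$ generates an algebra containing $\Delta(M)$. So (D1) excludes the other two alternatives in (W2), applied with $\mathcal M=M\bar\otimes Q_j$.

Thus the relative commutant of $\Delta(Q_n)$, which contains $\Delta(P_n)$, is not strongly nonamenable relative to $M\bar\otimes Q_j$. By (I2), $\Delta(P_n)$ is amenable relative to $M\bar\otimes Q_j$. By (T), the set $\{\Delta(u_b):b\in B_n\}$ is $j$-tight.

This cannot hold for all $j$. Indeed, by (T) that set lies within $1/4$ of $M\bar\otimes L(G_m)$ for some $m$. An element of $G_m$ is determined by its first $m+1$ coordinates. So the set would lie within $1/2$ of $\ell^2(G\times F)$ for a finite $F$. This gives $\Delta(L(B_n))\prec M\otimes1$, contradicting (D1).

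We can therefore choose $n\to j\to l$, and then $n\to l$. If $j\ne n$, then $P_n\subset Q_j$, so $\{\Delta(u_g):g\in G\}$ is $l$-tight. This gives $\Delta(M)\prec M\bar\otimes Q_l$, again contradicting (D1). Hence $j=n$.

In Steps 2 and 3 we fix $n$ and omit it from the notation.

**Step 2: a subgroup for $Q$.** By (D2), there are decreasing subgroups $\Sigma_k$ with $Q\prec L(\Sigma_k)$ and $P\prec L(\bigcup_kC_H(\Sigma_k))$. By (T), $L(B)\prec L(C_H(\Sigma_k))$ for some $k$. Put $\Sigma=\Sigma_k$. By (I3) and (2),
$$L(\Sigma)\prec L(B)'\cap M=Q .$$

By (I2), $\{v_hz:h\in\Sigma\}$ is tight for some nonzero projection $z$. Choose $a\in H$ with $z(a)\ne0$, and apply Step 1 and $(*)$ with $\varepsilon<|z(a)|$. This shows that $\Sigma a$ is tight. Hence $\Sigma$ is tight, so $L(\Sigma)\prec^sQ$. Also $Q\prec^sL(\Sigma)$ by (I2), because $Q$ is regular.

Next we show that each tight $\mathcal C\subset H$ lies in finitely many left cosets of $\Sigma$. Since $Q\prec L(\Sigma)$, there are $y\ne0$ and $y_1,\dots,y_r$ in $M$ with $(Q)_1y\subset\sum_iy_i(L(\Sigma))_1$. So for tight $\mathcal X$ and $\varepsilon>0$, the set $\mathcal Xy$ lies within $\varepsilon$ of $\ell^2(F\Sigma)$ for some finite $F\subset H$. Choose $a$ with $y(a)\ne0$. Taking $\mathcal X=\{v_{ha^{-1}}:h\in\mathcal C\}$ and $\varepsilon<|y(a)|$ gives $\mathcal C\subset F\Sigma$.

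By $(*)$, $(Q)_1$ is therefore uniformly approximated by the spaces $\ell^2(F\Sigma)$. The same holds with $\Sigma$ replaced by any finite-index subgroup $\Sigma'$. Multiplying on the right by a nonzero projection $z\in L(\Sigma')'\cap M$ gives $Q\prec L(\Sigma')z$. By (I3), $z(L(\Sigma')'\cap M)z\prec P$. As $z$ is arbitrary, (I2) gives
$$L(\Sigma')'\cap M\prec^sP\qquad\text{whenever }[\Sigma:\Sigma']<\infty.\tag7$$

**Step 3: a subgroup for $P$.** Put $\mathcal N=L(\Sigma)'\cap M$. Since $L(\Sigma)\prec Q$, there are projections $p\in L(\Sigma)$ and $p'\in Q$, a unital homomorphism $\theta:pL(\Sigma)p\to p'Qp'$, and a nonzero partial isometry $v\in p'Mp$ with $\theta(x)v=vx$.

Let $D$ be the relative commutant of the image of $\theta$ in $p'Qp'$. Then $vv^*\in P\bar\otimes D$. Also $v^*v=zp$ for a projection $z\in\mathcal N$ lying under the central support of $p$ in $L(\Sigma)$. We have
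$$v(z\mathcal Nzp)v^*=vv^*(P\bar\otimes D)vv^* .$$
By (7), this algebra intertwines into $P$. A diffuse subalgebra of $Q$ cannot intertwine into $P$. Hence $D$ has a minimal projection $d$ under the central support of $vv^*$.

Multiplying $v$ on the left by a partial isometry of $P\bar\otimes D$, and shrinking $z$, we may assume $vv^*=e\otimes d$ with $0\ne e\in P$. Then $v$ implements an isomorphism $z\mathcal Nz\cong ePe$. If $z'$ is the central support of $z$ in $\mathcal N$, it follows that $\mathcal Nz'$ is an amplification of $P$ and that $P\prec_M\mathcal Nz'$.

Choose decreasing finite-index normal subgroups $\Sigma^{(j)}\lhd\Sigma$ whose centralizers $\Omega_j=C_H(\Sigma^{(j)})$ exhaust $vC_H(\Sigma)$. We have $\mathcal N\subset L(vC_H(\Sigma))$, and $\Sigma$ normalizes each $\Omega_j$. So the algebras $\mathcal N_j=\mathcal N\cap L(\Omega_j)$ increase to $\mathcal N$.

By Lemma 4, $\mathcal Nz'\prec\mathcal N_jz'$ inside $\mathcal Nz'$ for some $j$. Since $\mathcal Nz'$ is a factor, there are a row $w$ over it with $ww^*=z'$ and a homomorphism $\theta'$ from $\mathcal Nz'$ into matrices over $\mathcal N_j$ with $xw=w\theta'(x)$. As $vw\neq0$, composing the two intertwinings gives $P\prec L(\Omega_j)$.

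By regularity, $P\prec^sL(\Omega_j)$. By (7), $L(\Omega_j)\prec^sP$.

**Step 4: conclusion.** Apply (D3) to $\Omega_j$ and $\Sigma^{(j)}$. Then (W1) shows that the amplification is $1$ and gives $H_n$, $\rho_n$ and $w_n$.

For $m\ne n$, the group $H_n$ is $m$-tight, since $L(H_n)=w_nP_nw_n^*$. By (6), $\rho_m(H_n)$ is finite. It is normal in the ICC group $W_m$, so it is trivial. ∎

## 7. Aligning all coordinates at once

The unitaries $w_n$ are so far unrelated to each other. The next proposition supplies the uniformity that fails for direct sums.

**Proposition 7.** *After conjugating $(v_h)$ by one unitary, and each $\rho_n$ by an element of $W_n$, the following hold.*

*(i) If $\langle u_g,v_h\rangle\ne0$, then $\rho_n(h)\in V_n\pi_n(g)V_n$ for all $n$.*

*(ii) There is a subgroup $\tilde\Lambda\le\Lambda\times H$, whose projection to $\Lambda$ has finite kernel and finite-index image, such that $v_h\in L(V)u_\lambda$ for $(\lambda,h)\in\tilde\Lambda$.*

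*(iii) $L(V)=L(V_H)$, where $V_H\le H$ consists of the elements with finite conjugation orbit under the projection of $\tilde\Lambda$ to $H$.*

*Proof.* By (6), $w_n^*v_hw_n$ is supported on $\pi_n^{-1}(\rho_n(h))\subset G$, and $w_nu_gw_n^*$ is supported on $\rho_n^{-1}(\pi_n(g))\subset H$. Approximate $w_n$ by finitely supported contractions. For each $n$ and $\varepsilon>0$, we obtain a finite $F_n\subset W_n$ with
$$\sup_g\sum_{h:\ \rho_n(h)\notin F_n\pi_n(g)F_n}|\langle u_g,v_h\rangle|^2<\varepsilon,\qquad\sup_h\sum_{g:\ \pi_n(g)\notin F_n\rho_n(h)F_n}|\langle u_g,v_h\rangle|^2<\varepsilon.\tag8$$

**Step 1: positive height.** Given $\lambda\in\Lambda$, sample $h\in H$ with probability $|u_\lambda(h)|^2$, and then $g\in G$ with probability $|\langle u_g,v_h\rangle|^2$.

Apply (T) to the unitaries $\Delta(u_\lambda)$ and the algebras $M\bar\otimes L(G_m)$. This gives $m$ such that $g\in G_m$ with probability at least $3/4$, uniformly in $\lambda$. Now use (8) for $n\le m+1$, followed by Lemma 3. We get a finite $F\subset G$, independent of $\lambda$, such that $g\in F\lambda F$ with probability at least $1/2$.

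Any fixed $g$ has probability at most $\max_h|u_\lambda(h)|^2$, because $\sum_h|\langle u_g,v_h\rangle|^2=1$. Hence $\max_h|u_\lambda(h)|^2\ge1/(2|F|^2)$. Lemma 5 provides $\tilde\Lambda$ and $\xi$. Note that $\tilde\Lambda$ has property (T).

**Step 2: localizing $\tilde\Lambda$.** For $\eta\in L^2(M)$ and $a\in W_n$, let $\mu_\eta(a)$ be the norm of the component of $\eta w_n$ on $\pi_n^{-1}(a)$. The map $\eta\mapsto\mu_\eta\in\ell^2(W_n)$ is Lipschitz. By (6), it intertwines the $\tilde\Lambda$-action $\eta\mapsto u_\lambda\eta v_h^*$ with the permutation action
$$a\mapsto\lambda a\rho_n(h)^{-1}.\tag9$$

Since $\mu_\xi$ is nonzero and invariant, (9) has a finite orbit $O$. So $\rho_n(h)\in O^{-1}\lambda O$ for all $(\lambda,h)\in\tilde\Lambda$. Combine this with (8), with (T) for $\tilde\Lambda$, and with Lemma 3. For every $\varepsilon>0$ there is a finite $F\subset G$ such that
$$\operatorname{dist}\big(v_h,\ell^2(F\lambda F)\big)<\varepsilon\qquad\text{for all }(\lambda,h)\in\tilde\Lambda.\tag{10}$$

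**Step 3: the unitary.** Let $\tilde\Lambda$ act on $M_2(M)$ by conjugation with $\mathrm{diag}(u_\lambda,v_h)$. The elements with $\|\cdot\|_2$-precompact orbit form a von Neumann algebra $\mathcal B$. As for any trace-preserving action, $L^2(\mathcal B)$ is the closed span of the finite-dimensional subrepresentations.

The diagonal corners of $\mathcal B$ are $L(V)$ and $L(V_H)$. Let $\mathcal K$ be its upper right corner, and let $1-z$ be the right support of $\mathcal K$. Then $z$ commutes with $v_h$ for all $(\lambda,h)\in\tilde\Lambda$, and the representation $\eta\mapsto u_\lambda\eta v_h^*$ on $L^2(M)z$ is weakly mixing. By (10),
$$\tau(z)=\langle v_h,v_hz\rangle\le\varepsilon+\sum_{a,b\in F}\big|\tau\big(u_a\,u_\lambda(u_bz)v_h^*\big)\big| .$$
Weak mixing makes the sum arbitrarily small for suitable $(\lambda,h)$. Hence $z=0$.

Since $L(V)$ is a factor, $\mathcal B$ is now a factor. Its two diagonal projections have equal trace, so $\mathcal K$ contains a unitary $\eta$. Replace $v_h$ by $\eta v_h\eta^*$ and $w_n$ by $\eta w_n$. Then $1\in\mathcal K$, so $\mathcal K=L(V)=L(V_H)$. This algebra contains the orbit $\{u_\lambda v_h^*\}$ of $1$. This proves (ii) and (iii).

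**Step 4: proof of (i).** The vector $\mu_1$ now has precompact orbit, so it is supported on finite orbits of (9). If $a,a'$ both have finite orbits, then $a'a^{-1}\in vC_{W_n}(\Lambda)=V_n$. Thus $w_n$ is supported on $\pi_n^{-1}(V_na)$ for some $a\in W_n$.

Replace $w_n$ by $w_nu_a^*$ and $\rho_n$ by $a\rho_n(\cdot)a^{-1}$. This preserves (6), and now $w_n\in L(\pi_n^{-1}V_n)$. So (i) follows from $v_h\in w_nu_{\rho_n(h)}Q_nw_n^*$. ∎

## 8. Proof of Theorem A

Keep the normalization of Proposition 7, and put $N=L(\bigoplus_nW_n)$.

Fix $h\in H$. By Proposition 7(i), for all large $n$ the element $\rho_n(h)$ lies in $E_n$, and its image under $E_n\to\Gamma$ does not depend on $n$. Call this image $q(h)$. It is the eventual value of every $g$ in the support of $v_h$. Thus $q:H\to\Gamma$ is an epimorphism, and with $H_0=\ker q$ we have
$$v_h\in Nu_{q(h)},\qquad N=L(H_0).\tag{11}$$

By Proposition 7(ii), $q(h)=\lambda$ for $(\lambda,h)\in\tilde\Lambda$. We may therefore regard $\tilde\Lambda$ as a subgroup of $H$. Proposition 7 also gives
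$$V_H=\{h:\rho_n(h)\in V_n\text{ for all }n\},\qquad\rho_n(h)\in V_n\,q(h)\quad(h\in\tilde\Lambda).\tag{12}$$

Let $\rho=(\rho_n):H\to\prod_nW_n$ and $A=\ker\rho$. Then $A\le V_H$. By Proposition 6, $\rho$ maps $\bigoplus_nH_n\le H_0$ isomorphically onto $\bigoplus_nW_n$.

**Step 1: $H_0=(\bigoplus_nH_n)\times A$.** Let $h\in H_0$. We must show that $\rho_n(h)=1$ for large $n$. By Proposition 7(i), $\rho_n(h)\in V_n$ for large $n$. After multiplying $h$ by an element of $\bigoplus H_n$, we may assume $h\in V_H$.

Then $h$ commutes with a finite-index subgroup $\tilde\Lambda'\le\tilde\Lambda$. For large $n$, the group $q(\tilde\Lambda')$ maps onto $\mathrm{SL}_3(\mathbb Z/p_n)$, because the latter is generated by elements of order $p_n$. Consider the quotient
$$V_n\rtimes\Lambda\longrightarrow V_n\rtimes\mathrm{SL}_3(\mathbb Z/p_n)\cong\mathbb Z*\mathrm{SL}_3(\mathbb Z/p_n).\tag{13}$$
By (12), the centralizer of $\rho_n(h)$ in this free product maps onto $\mathrm{SL}_3(\mathbb Z/p_n)$. But elements of infinite order in this free product have cyclic centralizers. Hence $\rho_n(h)=1$ for large $n$.

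**Step 2: $\rho(H)=G$.** Lift the generators of a finite presentation of $\Lambda$ to $H$. The relators then evaluate to elements of $H_0$. By Step 1 and Proposition 7(i), for large $n$ the images of the lifts under $\rho_n$ define a homomorphic section $\Lambda\to V_n\rtimes\Lambda$.

By property (T), the image of this section in the free product (13) is conjugate into the finite factor, and the conjugator can be taken in $V_n$. After conjugating $\rho_n$ by this element, the section is the standard one.

Now let $h$ and $\tilde c$ be lifts of $t_i$ and $c$. For large $n$, we have $\rho_n(\tilde c)=c$ and $\rho_n(h)=b_nt_i$ with $b_n\in U_n$. Since $[h,\tilde c]\in H_0$, these two elements commute for large $n$. Thus $c$ fixes $b_n$. But $c$ permutes the free generators of $U_n$ without fixed points, so $b_n=1$.

It follows that, for each $h\in H$, $\rho_n(h)=q(h)$ for all large $n$. So $\rho(H)\subset G$. This image contains $\bigoplus W_n$ and maps onto $\Gamma$, so it equals $G$.

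**Step 3: $A$ is ICC and amenable.** By (11) and Step 1,
$$N=L\Big(\bigoplus_nH_n\Big)\bar\otimes L(A).\tag{14}$$
Since $N$ is a factor, $A$ is ICC.

Write $N=N_{\le m}\bar\otimes N_{>m}$ according to the coordinates of $G$. For every $n$ we have $L(A)\subset w_nQ_nw_n^*$, so $(L(A))_1$ is $n$-tight. By (I1), $L(A)\prec^sN_{>m}$ inside $N$. By (I2), there is an $L(A)$-central state $\phi_m$ on $B(L^2N_{\le m})\bar\otimes N_{>m}$ extending $\tau|_N$.

Let $\Psi_m:B(L^2N)\to B(L^2N_{\le m})\otimes1$ be the compression map. It is $N_{\le m}$-bimodular, and $\phi_m\circ\Psi_m$ restricts to $\tau$ on $N$. For $x\in L(A)$ and $T\in B(L^2N)$, Cauchy–Schwarz gives
$$|\phi_m\Psi_m(xT-Tx)|\le4\|T\|\,\|x-\mathbb E_{N_{\le m}}(x)\|_2\longrightarrow0 .$$
A weak\* cluster point of the states $\phi_m\circ\Psi_m$ is a hypertrace for $L(A)$. So $A$ is amenable.

We may now assume $A\ne1$. Let $\beta:H\to\operatorname{Aut}(A)$ be the conjugation action. By Step 1, it induces a homomorphism $\bar\beta:\Gamma\to\operatorname{Out}(A)$.

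**Step 4: $R\le\ker\bar\beta$.** Fix a free ultrafilter $\omega$, and let $\mathcal Z=L(A)'\cap L(A)^\omega$. By (14), $\mathcal Z$ commutes with $N$. By (11), $\operatorname{Ad}v_h$ and $\operatorname{Ad}u_{q(h)}$ agree on $\mathcal Z$. In particular, $\mathcal Z$ is invariant under $\operatorname{Ad}u_\gamma$ for every $\gamma\in\Gamma$.

Since $L(A)\subset L(V)$, we get $\mathcal Z\subset L(\gamma V\gamma^{-1})^\omega$ for all $\gamma$. Property (T) of $B_n$ and (2) also give $\mathcal Z\subset Q_n^\omega$ for all $n$. Expectations onto subgroup algebras commute. Hence, for every nonempty finite $\Phi\subset\Gamma$ and every $m$,
$$\mathcal Z\subset L\Big(\bigoplus_{n>m}\ \bigcap_{\gamma\in\Phi}\gamma V_n\gamma^{-1}\Big)^\omega .$$

The $n$-th summand is the free group on $\bigcap_{\gamma\in\Phi}\gamma X_n$. Given $r\in R$, Proposition 1(c) provides $\Phi$ and $m$ for which $r$ centralizes the entire direct sum. So, if $q(h)=r$, then $\beta(h)$ is centrally trivial on $L(A)\cong\mathcal R$. By (C), it is inner on $L(A)$.

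Comparing Fourier coefficients of an implementing unitary shows that $\beta(h)$ agrees with an inner automorphism of $A$ on a finite-index subgroup. Since $A$ is ICC, they agree everywhere.

**Step 5: $\bar\beta$ is trivial.** Since $A\le V_H$, all orbits of $\tilde\Lambda$ on $A$ are finite. So the closure $\mathbf K$ of $\beta(\tilde\Lambda)$ in $\operatorname{Aut}(A)$, for pointwise convergence, is profinite.

Choose $\tilde z\in\tilde\Lambda$ with $q(\tilde z)=e_{12}(m)$ for some $m\ge1$, and $\tilde t\in H$ with $q(\tilde t)=t_1$. Put $\zeta=\beta(\tilde z)$ and $\alpha=\beta(\tilde t)$. By Proposition 1(d) and Step 4,
$$\alpha\zeta\alpha^{-1}=\operatorname{Ad}(a)\,\zeta\quad\text{for some }a\in A .$$
Choose $k\geq1$ with $\zeta^k(a)=a$. Replace $\tilde z$ by $\tilde z^k$, $m$ by $km$, and $a$ by $a\zeta(a)\cdots\zeta^{k-1}(a)$. Then $\zeta(a)=a$, so $[\alpha,\zeta^j]=\operatorname{Ad}(a^j)$ for all $j$.

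Let $\tilde\Lambda_a\le\tilde\Lambda$ be the stabilizer of $a$, which has finite index. All these commutators commute with $\beta(\tilde\Lambda_a)$. By continuity,
$$[\alpha,\zeta']\text{ commutes with }\beta(\tilde\Lambda_a)\quad\text{for every }\zeta'\in\overline{\langle\zeta\rangle}.\tag{15}$$

Let $m'$ be the odd part of $m$, and let $y=e_{12}(m'/2)$. Finite quotients of the additive group $\mathbb Z[1/2]$ have odd order. So $y$ and $e_{12}(m)$ generate the same subgroup in every finite quotient of $\Lambda$. Hence $y$ belongs to $q(\tilde\Lambda)$, and lies in the closure of $\langle e_{12}(m)\rangle$ for the profinite topology of $q(\tilde\Lambda)$.

The group $F_0=\tilde\Lambda\cap H_0$ is finite, and $\beta$ induces a homomorphism from $q(\tilde\Lambda)$ to the profinite group $\mathbf K/\beta(F_0)$. The image of $y$ therefore lies in the image of the compact group $\overline{\langle\zeta\rangle}$. So some lift $\tilde y\in\tilde\Lambda$ of $y$ satisfies $\beta(\tilde y)\in\overline{\langle\zeta\rangle}$.

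Choose $l\ge1$ with $e_{13}(l)\in q(\tilde\Lambda_a)$. By (15),
$$[[t_1,e_{12}(m'/2)],e_{13}(l)]\in\ker\bar\beta .$$
By Proposition 1(d), this element is not in $R$, and $\Gamma/R$ is simple. Therefore $\ker\bar\beta=\Gamma$.

**Conclusion.** The group $H$ acts on the centerless normal subgroup $A$ by inner automorphisms. Thus $H=C_H(A)\times A$, and $C_H(A)\cong H/A\cong G$. The converse implication in Theorem A follows from Lemma 2 and (C).

It remains to count. There are $2^{\aleph_0}$ finitely generated groups $K$ up to isomorphism, and a countable group contains only countably many of them. So the construction gives $2^{\aleph_0}$ non-isomorphic groups $G$.

None of them has a nontrivial amenable direct factor $A$. Indeed, $\pi_n(A)$ would be an amenable direct factor of the centerless group $W_n$. The image of $B_n$ in it is finite, so $\pi_n(A)\le vC_{W_n}(B_n)=1$ for all $n$. By the first part of the theorem, non-isomorphic groups in this family therefore have non-isomorphic factors. ∎

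## References

- [AMCOS] J. F. Ariza Mejía, I. Chifan, D. Osin, B. Sun, *McDuff superrigidity for group II$_1$ factors*, arXiv:2511.23123.
- [AMO] G. Arzhantseva, A. Minasyan, D. Osin, *The SQ-universality and residual properties of relatively hyperbolic groups*, J. Algebra 315 (2007).
- [CdSS] I. Chifan, R. de Santiago, T. Sinclair, *W\*-rigidity for the von Neumann algebras of products of hyperbolic groups*, Geom. Funct. Anal. 26 (2016).
- [CU] I. Chifan, B. Udrea, *Some rigidity results for II$_1$ factors arising from wreath products of property (T) groups*, arXiv:1804.04558.
- [CY] I. Chifan, Z. Yang, *Bi-exact wreath-like product groups*, arXiv:2609.24923.
- [Co1] A. Connes, *Outer conjugacy classes of automorphisms of factors*, Ann. Sci. École Norm. Sup. 8 (1975).
- [Co2] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).
- [DD] C. Ding, D. Drimbe, *Relative solidity for biexact groups in measure equivalence*, preprint, 2025.
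- [DHI] D. Drimbe, D. Hoff, A. Ioana, *Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups*, J. Reine Angew. Math. 757 (2019).
- [ES] G. Elek, E. Szabó, *Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property*, Math. Ann. 332 (2005).
- [Io] A. Ioana, *Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors*, Geom. Funct. Anal. 22 (2012).
- [IPV] A. Ioana, S. Popa, S. Vaes, *A class of superrigid group von Neumann algebras*, Ann. of Math. 178 (2013).
- [KN] A. Kar, N. Nikolov, *A non-LEA sofic group*, Proc. Indian Acad. Sci. Math. Sci. 127 (2017).
- [V1] S. Vaes, *Explicit computations of all finite index bimodules for a family of II$_1$ factors*, Ann. Sci. École Norm. Sup. 41 (2008).
- [V2] S. Vaes, *One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor*, Math. Ann. 355 (2013).
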